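# Finite-time blow-up of Bose gases below the critical temperature, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the Boltzmann–Nordheim equation for bosons with Maxwellian or soft potentials breaks down in finite time if its temperature is below the critical one. Neither isotropy nor spatial homogeneity is assumed. The same holds for the bosonic Landau equation, including the Coulomb case. We also prove the conjecture that every solution of the bosonic Fokker–Planck equation with supercritical mass blows up in finite time. For hard potentials, including hard spheres, we obtain only a lower bound on the growth of the solution.

## 1. Introduction

### 1.1. The equations

Let $d\ge3$ and let $\mathbb T^d$ be a flat torus of volume 1. We study nonnegative solutions of
$$\partial_t f+v\cdot\nabla_x f=Q(f),\qquad (x,v)\in\mathbb T^d\times\mathbb R^d. \tag{1.1}$$
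Spatially homogeneous solutions are a special case. Throughout,
$$h=f(1+f),\qquad s(f)=(1+f)\log(1+f)-f\log f,\qquad g=s'(f)=\log(1+1/f)\in(0,\infty].$$

Let $d\sigma$ be the uniform probability measure on $\mathbb S^{d-1}$. For $z=v_*-v$ put
$$z^\pm=\tfrac12(z\pm|z|\sigma),\qquad \vartheta=\sigma\cdot z/|z|,\qquad v'=v+z^+,\qquad v'_*=v+z^-.$$
As usual, $f_*=f(v_*)$, $f'=f(v')$ and $f'_*=f(v'_*)$. We consider three collision operators, each with its entropy dissipation.

**Boltzmann–Nordheim.** Let $B=|z|^\gamma b(\vartheta)$, where $\gamma>-d$ and $b$ is continuous and positive on $(-1,1)$. Put
$$X=ff_*(1+f')(1+f'_*),\qquad Y=f'f'_*(1+f)(1+f_*),\qquad J=(X-Y)\log(X/Y).$$
Here $J=0$ if $X=Y=0$, and $J=\infty$ if exactly one of $X,Y$ vanishes. Then
$$Q_{\rm B}(f)=\iint B\,(Y-X)\,d\sigma\,dv_*,\qquad D_{\rm B}(f)=\frac14\iiint B\,J\,d\sigma\,dv_*\,dv.$$
The cases $\gamma<0$, $\gamma=0$ and $\gamma>0$ are called soft, Maxwellian and hard potentials. Hard spheres have $\gamma=1$.

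**Landau.** Let $-d\le\gamma\le0$, and write $|z\wedge\xi|^2=|z|^2|\xi|^2-(z\cdot\xi)^2$. Then
$$Q_{\rm L}(f)=\nabla\cdot\int|z|^\gamma\big(|z|^2I-z\otimes z\big)(h_*\nabla f-h\nabla f_*)\,dv_*,$$
$$D_{\rm L}(f)=\frac12\iint|z|^\gamma hh_*\,|z\wedge(\nabla g-\nabla g_*)|^2\,dv_*\,dv.$$
The Coulomb case is $d=3$, $\gamma=-3$.

**Fokker–Planck (Kaniadakis–Quarati).**
$$Q_{\rm F}(f)=\nabla\cdot(\nabla f+vh),\qquad D_{\rm F}(f)=\int h\,|\nabla g-v|^2\,dv.$$

We use $D_{\rm L}$ and $D_{\rm F}$ only for *regular* functions of $v$, meaning that $f$ is locally bounded and $\sqrt f\in H^1_{\rm loc}$. Nonnegative $C^2$ functions are regular. We set $\nabla g=0$ where $f=0$, so that $h\nabla g=-\nabla f$ a.e.

For an initial datum $f_0$ with finite positive mass and finite energy, let
$$N=\iint f_0,\qquad u=\frac1N\iint vf_0,\qquad E=\iint|v-u|^2f_0 .$$
The gas is *below the critical temperature* if
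$$N>\kappa E^{d/(d+2)},\qquad \kappa=\zeta(d/2)\Big(\frac{2\pi}{d\,\zeta(d/2+1)}\Big)^{d/(d+2)}. \tag{1.2}$$
This is exactly the range in which the equilibrium contains a Dirac mass. For $Q_{\rm F}$ the temperature is fixed, and the corresponding condition is $N>N_c:=(2\pi)^{d/2}\zeta(d/2)$.

### 1.2. Previous results

For three-dimensional hard spheres, Escobedo and Velázquez [EV1, EV2] proved that bounded, spatially homogeneous, *isotropic* solutions blow up in finite time under (1.2). Condensation of isotropic measure solutions is proved there, by Lu [Lu2], and by Cai and Lu [CL]. Luo and Liu [LuoL] recently extended it to a wider class of kernels. All these proofs use the reduction of the equation to the energy variable $|v|^2/2$.

Without isotropy, Briant and Einav [BE] proved local well-posedness of the homogeneous equation for $0\le\gamma\le1$. Li and Lu [LL] proved global existence for small data at very high temperature. At low temperature it is known that no solution stays bounded uniformly for all time ([Lu1]; see the introduction of [LL]). This does not distinguish blow-up from slow growth in infinite time. To my knowledge, finite-time blow-up below the critical temperature has not been proved without isotropy for any kernel.

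For the bosonic Landau equation, condensation is expected on physical grounds [Ch], but I know of no blow-up theorem. The classical homogeneous Landau equation does not blow up [GS].

For $Q_{\rm F}$, blow-up of all solutions with $N>N_c$ is stated as a conjecture in [CCLR], and again in 2026 in [APT], which notes that only the homogeneous problem had been studied. Toscani [To] proved blow-up for sufficiently large mass or sufficiently concentrated data. Hopf [Ho] analysed isotropic solutions beyond blow-up.

### 1.3. Results

Call a solution of (1.1) with $Q=Q_{\rm B}$ or $Q_{\rm L}$ *entropic* on $[0,T]$ if it is a nonnegative measurable function and, for a.e. $t\in[0,T]$,
$$\iint f(t)=N,\qquad \iint|v-u|^2f(t)\le E,\qquad \iint s(f(t))\ge\iint s(f_0)+\int_0^t\!\!\int D(f)\,dx\,dt'. \tag{1.3}$$
For $Q_{\rm L}$ we also require $f(t,x,\cdot)$ to be regular for a.e. $(t,x)$. Only these properties are used, so the sense in which (1.1) holds does not matter.

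**Theorem 1.** *Let $Q=Q_{\rm B}$ or $Q_{\rm L}$, with $\gamma\le0$, and let $\varepsilon>0$. If $N\ge(1+\varepsilon)\kappa E^{d/(d+2)}$ and an entropic solution exists on $[0,T]$, then*
$$T\le C_\varepsilon N^{-1-\gamma/d}.$$
*The constant depends only on $\varepsilon$, $d$ and the kernel.*

For $Q_{\rm B}$ no boundedness is assumed. Thus there is not even a global $L^1$-valued solution satisfying (1.3), such as a renormalized one. For bounded data the theorem gives blow-up in the usual sense.

**Corollary 2.** *Let $Q=Q_{\rm B}$, with $-d<\gamma\le0$ and $b$ bounded. Let $f_0\geq 0$ satisfy (1.2).*

*(a) If $f_0=f_0(v)$ is bounded, the unique maximal solution in $L^\infty\cap L^1((1+|v|^2)dv)$ has a finite lifespan $T_*$, and $\|f(t)\|_\infty\to\infty$ as $t\uparrow T_*$.*

*(b) If $e^{\alpha|v|^2}f_0(x,v)$ is bounded for some $\alpha>0$, the unique maximal mild solution in this class has a finite lifespan $T_*$, and $\|e^{\alpha|v|^2}f(t)\|_\infty\to\infty$ as $t\uparrow T_*$.*

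**Theorem 3.** *Let $Q=Q_{\rm F}$ and $N\ge N_c+\varepsilon$. Let $f\ge0$ be a bounded classical solution on $[0,T]$ with $\sup_t\iint(1+|v|^2)f<\infty$. Then*
$$T\le C_\varepsilon\Big(1+\iint|v|^2f_0\Big).$$
*The same holds if the transport term is $v\cdot\nabla_xh$, as in [APT].*

I do not prove finite-time blow-up for hard potentials. In particular, the anisotropic hard-sphere problem remains open. The method gives the following quantitative statement.

**Theorem 4.** *Let $Q=Q_{\rm B}$, with $\gamma>0$, and let $N\ge(1+\varepsilon)\kappa E^{d/(d+2)}$. Every entropic solution on $[0,T]$ satisfies*
$$\int_0^T(1+\|f(t)\|_\infty)^{-\gamma/d}\,dt\le C_\varepsilon N^{-1-\gamma/d}.$$

This applies to the solutions of [BE]; see Section 6. For hard spheres in $\mathbb R^3$ under (1.2), such a solution either blows up in finite time or satisfies $\limsup_{t\to\infty}t^{-3}\|f(t)\|_\infty=\infty$.

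### 1.4. The idea

Our argument has a parallel in the work of Cortés and Escobedo on Compton scattering [CE, Sections 4–5], which builds on [EM]. There, the dissipation of the highly occupied part of the gas is a sign-definite *pair energy*. Its integrability in time forces the limit to consist of Dirac masses that do not interact. Their pair kernel vanishes on the diagonal, so a single Dirac mass costs nothing.

We find such a pair energy inside the four-particle functional $D_{\rm B}$. Up to a small error, $D_{\rm B}$ controls
$$\iint_{f,f_*\ge H,\ |v-v_*|\le1}ff_*\,|v-v_*|^{\max(\gamma,0)}\qquad\text{for large }H.$$
For $\gamma\le0$ this kernel does *not* vanish on the diagonal. Hence not even one Dirac mass can be approached with small dissipation. Below the critical temperature, entropy must then be produced at a rate bounded from below. This can last only a finite time.

The main new tool is the growth lemma of Section 3, which replaces isotropy.

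## 2. Reduction to a lower bound for the dissipation

We write $B_R$ for the closed ball of radius $R$ centred at $0$. Maximizing over $f\ge0$ gives
$$0\le s(f)\le\alpha f-\log(1-e^{-\alpha})\qquad(\alpha>0). \tag{2.1}$$
Call $f$ a *Bose–Einstein function* if $f/(1+f)=Ae^{-\beta|v-p|^2/2}$ a.e., with $0<A\le1$, $\beta>0$ and $p\in\mathbb R^d$.

**Lemma 2.1.** *A Bose–Einstein function satisfies $\int f\le\kappa(\int|v|^2f)^{d/(d+2)}$. If $\beta=1$, it also satisfies $\int f\le N_c$.*

*Proof.* Put $\ell_r=\sum_{k\ge1}A^kk^{-r}$. Expanding $f$ in a geometric series gives
$$\int f=(2\pi/\beta)^{d/2}\ell_{d/2},\qquad \int|v|^2f\ge\int|v-p|^2f=\frac d\beta(2\pi/\beta)^{d/2}\ell_{d/2+1}.$$
The second claim follows. Moreover,
$$\frac{(\int f)^{1+2/d}}{\int|v|^2f}\le\frac{2\pi}d\,\ell_{d/2}^{2/d}\,\frac{\ell_{d/2}}{\ell_{d/2+1}}.$$
The last quotient is the mean of $k$ for the weights $A^kk^{-d/2-1}$. It increases with $A$, because its derivative in $\log A$ is a variance. So the right side is largest at $A=1$, where it equals $\kappa^{1+2/d}$. ∎

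Put $\nu=\max(\gamma,0)$. Let $\widetilde D=D$ if $\nu=0$. If $\nu>0$, we consider only bounded $f$ and let $\widetilde D(f)=(1+\|f\|_\infty)^{\nu/d}D(f)$.

**Proposition 2.2.** *Let $D=D_{\rm B}$ or $D_{\rm L}$. For each $\varepsilon>0$ there is $c_\varepsilon>0$ with the following property. If $f\ge0$ has finite mass $\rho=\int f\,dv$ and $\rho\ge(1+\varepsilon)\kappa(\int|v-u|^2f)^{d/(d+2)}$ for some $u$, then*
$$\widetilde D(f)\ge c_\varepsilon\,\rho^{2+\gamma/d}.$$

*Proof of Theorems 1 and 4.* Apply the proposition with $\varepsilon/2$. At a.e. $(t,x)$, leaving out the times with $\|f(t)\|_\infty=\infty$ if $\nu>0$, it gives
$$\int f\,dv\le(1+\tfrac\varepsilon2)\,\kappa\Big(\int|v-u|^2f\,dv\Big)^{d/(d+2)}+C_\varepsilon\widetilde D(f)^{d/(2d+\gamma)}.$$
Both exponents are at most 1. Integrating in $x$ and using Jensen's inequality and (1.3), we get
$$\int\widetilde D(f)\,dx\ge c'_\varepsilon N^{2+\gamma/d}.$$
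On the other hand, (2.1) with $\alpha=\beta|v-u|^2$ gives $\iint s(f(t))\le\beta E+C\beta^{-d/2}$. Optimizing in $\beta$ and using (1.3), we obtain
$$\int_0^T\!\!\int D(f)\,dx\,dt\le CE^{d/(d+2)}\le CN.$$
The last two displays prove both theorems. ∎

Proposition 2.2 is invariant under translations. It is also invariant under $f\mapsto f(\cdot/R)$, which multiplies mass, energy and dissipation by $R^d$, $R^{d+2}$ and $R^{2d+\gamma}$. So if it fails, there is a sequence with
$$\int f_j=1,\qquad\int|v|^2f_j\le E_0:=\big((1+\varepsilon)\kappa\big)^{-(d+2)/d},\qquad\widetilde D(f_j)\to0. \tag{2.2}$$
We shall show that **every sequence satisfying (2.2) has a subsequence converging in $L^1$ to a Bose–Einstein function**. By Fatou's lemma, this contradicts Lemma 2.1. Sections 3–5 treat $D_{\rm B}$, and Section 8 treats $D_{\rm L}$.

## 3. A growth lemma

The vectors $z^+$ and $z^-$ are orthogonal, their sum is $z$, and $|z^\pm|^2=|z|^2(1\pm\vartheta)/2$. If $z$ is uniform on a sphere centred at $0$ and $\vartheta$ is fixed, then $z^\pm$ is also uniform on such a sphere. Hence, for $F,w\ge0$ and $r>-d$,
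$$\iint F(z^\pm)\,w(\vartheta)\,|z|^r\,dz\,d\sigma=\int\Big(\frac{1\pm\vartheta}2\Big)^{-(d+r)/2}w(\vartheta)\,d\sigma\ \int F(z)\,|z|^r\,dz. \tag{3.1}$$

Let $d\mu=|z|^\nu dz$, $n=d+\nu$ and $a=\frac{21}{20}\cdot\frac nd$. For a Borel function $U:\mathbb R^d\to[0,\infty]$, put
$$A_\lambda=\{U\le\lambda\},\qquad V(\lambda)=\mu(A_\lambda\cap B_1).$$
Given $L>1$ and $\tau\in[1/8,1)$, call $(z,\sigma)$ *$\lambda$-bad* if $|z|\le L$, $|\vartheta|\le\tau$, and at least one of the following holds:

- (i) $U(z)\le\lambda$ and $U(z^+)>3U(z)$;
- (ii) $U(z^+)+U(z^-)\le\lambda$ and $U(z)>\frac{11}{10}\big(U(z^+)+U(z^-)\big)$.

Let $\Theta(\lambda)$ be the $d\mu\,d\sigma$-measure of the set of $\lambda$-bad pairs. It is nondecreasing in $\lambda$. The lemma says that the sublevel sets of $U$ grow faster than linearly unless there are many bad pairs.

**Lemma 3.1.** *There are $K,L>1$, $\tau\in[1/8,1)$ and $C$, depending only on $d$ and $\nu$, such that*
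$$V(\lambda)\le\tfrac12K^{-a}V(K\lambda)+C\,\Theta(K\lambda)$$
*for every $U$ and every $\lambda>0$ with $|A_{K\lambda}|\le\mu(B_1)/2$.*

*Proof.* Since $d\ge3$, we have $(4/3)^n\ge(64/27)^{n/d}>(11/5)^a$. Fix an integer $k$ so large that
$$L=(4/3)^k\quad\text{and}\quad K=27\,(11/5)^k\quad\text{satisfy}\quad L^n\ge8^{n+1}K^a.$$
Write $m(R,\lambda)=\mu(B_R\setminus A_\lambda)$.

*Step 1: an almost full ball can be enlarged.* Let $4R/3\le L$, $z\in B_{4R/3}\setminus A_{11\lambda/5}$ and $|\vartheta|\le1/8$. Then $z^\pm\in B_R$. Either one of $z^\pm$ lies outside $A_\lambda$, or $(z,\sigma)$ is $2\lambda$-bad by (ii). Integrating this alternative with (3.1) gives
$$m(4R/3,\,11\lambda/5)\le C\big(m(R,\lambda)+\Theta(2\lambda)\big).$$
Iterating $k$ times, we obtain for $R\le1$
$$m(LR,K\lambda)\le C_1\big(m(R,27\lambda)+\Theta(K\lambda)\big). \tag{3.2}$$
The constant $C_1$ does not depend on $\tau$. Put $\varepsilon_0=1/(4C_1)$.

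*Step 2: three collisions spread a point over a ball.* Starting from $z_0=z\ne0$, define $z_{i+1}=z_i^+$ using independent uniform directions $\sigma_0,\sigma_1,\sigma_2$. We claim that there is $p_0>0$ such that, for Borel sets $S\subset B_{|z|/8}$,
$$\mathbb P(z_3\in S)\le2p_0\quad\Longrightarrow\quad\mu(S)\le\varepsilon_0\,\mu(B_{|z|/8}). \tag{3.3}$$

By rotation and scaling, we may take $z=e_1$. One step can turn a vector by any angle $\psi\in(-\pi/2,\pi/2)$, in any plane containing it, while multiplying its length by $\cos\psi$. To reach a direction at angle $\varphi\in[0,\pi]$ from $e_1$, use the three angles $\psi$, $(\varphi-\psi)/2$, $(\varphi-\psi)/2$. As $\psi$ goes from $\varphi/3$ to $\pi/2$, the final length varies continuously from $\cos^3(\varphi/3)\ge1/8$ to $0$.

Thus the image of the map $(\sigma_0,\sigma_1,\sigma_2)\mapsto z_3$ contains $B_{1/8}\setminus\{0\}$. The map is smooth on the open set where $z_3\ne0$. By Sard's theorem, any $S\subset B_{1/8}$ of positive measure has a nonzero density point that is a regular value. Near a preimage of that point the map is a submersion, so $\mathbb P(z_3\in S)>0$. Therefore the finite measure $\mu|_{B_{1/8}}$ is absolutely continuous with respect to the law of $z_3$. This proves (3.3).

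Now fix $\tau$ so that $3\,\mathbb P(|\vartheta|>\tau)\le p_0$. Let $P(z)$ be the probability that all three steps have $|\vartheta|\le\tau$ and at least one pair $(z_i,\sigma_i)$ is $K\lambda$-bad. Applying (3.1) $i$ times to the term with index $i$ gives
$$\int P\,d\mu\le C_2\,\Theta(K\lambda). \tag{3.4}$$

Suppose that $z\in A_\lambda\cap B_1$ and $P(z)\le p_0$. With probability at least $1-2p_0$, all three steps have $|\vartheta|\le\tau$ and none is bad. In that event, (i) gives $U(z_i)\le3^i\lambda$ for $i=1,2,3$. So (3.3) yields
$$m(|z|/8,\,27\lambda)\le\varepsilon_0\,\mu(B_{|z|/8}). \tag{3.5}$$

*Step 3: conclusion.* Put $V=V(\lambda)$ and $\delta=\min\{1/(4C_2),\ \varepsilon_08^{-n}/2\}$. If $\Theta(K\lambda)\ge\delta V$, the lemma holds with $C=1/\delta$. Assume that $\Theta(K\lambda)<\delta V$.

By (3.4), the set $\{P>p_0\}$ has $\mu$-measure at most $V/4$. The set $\{z:\mu(B_{|z|})<V/2\}$ has $\mu$-measure $V/2$. Choose $z\in A_\lambda\cap B_1$ outside both sets, and put $R=|z|/8$. Then
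$$\mu(B_R)\ge8^{-n}V/2,\qquad\Theta(K\lambda)\le\varepsilon_0\,\mu(B_R).$$
By (3.2) and (3.5), $m(LR,K\lambda)\le\frac12\mu(B_R)$. Hence
$$\mu(A_{K\lambda}\cap B_{LR})\ge\tfrac12\mu(B_{LR})\ge\tfrac14L^n8^{-n}V\ge2K^aV.$$
By hypothesis, the left side is at most $(LR)^\nu\mu(B_1)/2$. Comparison with the second term shows that $LR\le1$. Therefore $V(K\lambda)\ge2K^aV$. ∎

## 4. The pair energy

Put $q=a-1$, so that $q>\nu/d$. We use finite Borel representatives of all densities.

**Proposition 4.1.** *If $f\geq0$, $\int f=1$ and $H\ge4$, then*
$$\iint_{f,f_*\ge H,\ |v-v_*|\le1}ff_*\,|v-v_*|^\nu\,dv\,dv_*\le C\big(D_{\rm B}(f)+H^{-q}\big).$$

*Proof.* Put $G=g+g_*$ and $G'=g'+g'_*$, so that $X/Y=e^{G'-G}$. We use the elementary facts
$$1+f=\frac1{1-e^{-g}},\qquad f\le\frac1g,\qquad f\ge\frac1{2g}\ \text{ if }g\le1,$$
and $1-e^{-cr}\ge c(1-e^{-r})$ for $0\le c\le1$ and $r\geq0$.

For each $v$, apply Lemma 3.1 to $U(z)=g(v)+g(v+z)$, and call the resulting functions $V_v$ and $\Theta_v$. With this choice,
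$$U(z)=G,\qquad U(z^+)=g+g',\qquad U(z^+)+U(z^-)=2g+G'.$$

*Step 1: bad pairs produce entropy.* We claim that if $(z,\sigma)$ is $\lambda$-bad and $\lambda\le1$, then
$$J\ge\frac{f(v)}{440\,\lambda}. \tag{4.1}$$
For a bad pair, one of $G,G'$ is finite. If the other is infinite, then $J=\infty$. So assume both are finite, and put $\delta=|G-G'|$.

In case (i), $G\le\lambda$ and $G'>2G$. Thus $\delta\ge G'/2$, and
$$J=X(1-e^{-\delta})\,\delta\ge ff_*\Big(\frac{1-e^{-\delta}}{1-e^{-G'}}\Big)^2\ge\frac{ff_*}4\ge\frac f{8\lambda}.$$
In case (ii), $G'\le\lambda$ and $G>\frac{11}{10}G'$. Thus $\delta\ge G/11$ and $\delta\ge G'/10$, and
$$J=(1+f)\cdot(1+f_*)(1-e^{-\delta})\cdot f'\delta\cdot f'_*\ge f\cdot\frac1{11}\cdot\frac1{20}\cdot\frac1{2\lambda}.$$
This proves (4.1).

Define
$$\mathcal V(\lambda)=\int f(v)V_v(\lambda)\,dv,\qquad\mathcal T(\lambda)=\int f(v)\Theta_v(\lambda)\,dv.$$
By (4.1), $f(v)\int_0^1\mathbf 1_{\{(z,\sigma)\text{ is }\lambda\text{-bad}\}}\,\lambda^{-2}d\lambda\le440J$. Also $B\ge c|z|^\nu$ when $|z|\le L$ and $|\vartheta|\le\tau$. Hence
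$$\int_0^1\mathcal T(\lambda)\,\frac{d\lambda}{\lambda^2}\le CD_{\rm B}(f). \tag{4.2}$$
We also have the a priori bound
$$\int_0^1\mathcal V(\lambda)\,\frac{d\lambda}{\lambda^2}\le\int f\,dv\int_{g_*\le1}\frac{dv_*}{g_*}\le2. \tag{4.3}$$

*Step 2: summation over levels.* For $\lambda\le1$ we have $|\{g\le\lambda\}|\le2\lambda$. So Lemma 3.1 gives
$$\mathcal V(\lambda/K)\le\tfrac12K^{-a}\mathcal V(\lambda)+C\mathcal T(\lambda)\qquad\text{for }\lambda\le\lambda_0:=\min\{1,\mu(B_1)/4\}.$$
Put
$$\eta=4/H,\qquad\omega(\lambda)=\lambda^{-2}\min\{1,(\eta/\lambda)^q\},\qquad\mathcal I=\int_0^1\mathcal V\omega\,d\lambda.$$
By (4.3), $\mathcal I$ is finite. Since $K^{-1}\omega(\lambda/K)\le K^a\omega(\lambda)$, a change of variables and (4.2) give
$$\int_0^{\lambda_0/K}\mathcal V\omega\,d\lambda\le\tfrac12\mathcal I+CD_{\rm B}(f).$$
By (4.3), the integral over $[\lambda_0/K,1]$ is at most $C\eta^q$. Therefore $\mathcal I\le C(D_{\rm B}(f)+\eta^q)$.

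Finally,
$$\mathcal I\ge\int_0^\eta\mathcal V(\lambda)\,\frac{d\lambda}{\lambda^2}=\iint_{|v-v_*|\le1}f\,\Big(\frac1G-\frac1\eta\Big)_+|v-v_*|^\nu\,dv\,dv_*.$$
Where $f\ge f_*\ge H$, we have $G\le2/f_*\le\eta/2$, so $1/G-1/\eta\ge f_*/4$. Symmetry in $v$ and $v_*$ finishes the proof. ∎

**Corollary 4.2.** *A sequence satisfying (2.2) with $D=D_{\rm B}$ does not concentrate:*
$$\lim_{H\to\infty}\limsup_{j\to\infty}\int_{f_j\ge H}f_j=0.$$

*Proof.* Drop the index $j$. Let $0\le w\le f$ have mass $m>0$. At least half of this mass lies in the ball of radius $(2E_0/m)^{1/2}$. Since $m\le1$, that ball is covered by at most $Cm^{-d/2}$ disjoint cubes of diameter 1. By Cauchy–Schwarz,
$$\mathcal P(w):=\iint_{|v-v_*|\le1}ww_*\ge c\,m^{2+d/2}. \tag{4.4}$$
If $\nu=0$, take $w=f\mathbf 1_{f\ge H}$ and apply Proposition 4.1.

If $\nu>0$, take $w=f\mathbf 1_{H\le f<2H}$. Splitting the integral at $|v-v_*|=r$ gives
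$$\mathcal P(w)\le CHr^d+Cr^{-\nu}(D_{\rm B}+H^{-q}).$$
Choose $r^n=(D_{\rm B}+H^{-q})/H$. With (4.4), this gives, for some $\theta=\theta(d,\nu)\in(0,1)$,
$$\int_{H\le f<2H}f\le C\big(H^{\nu/d}D_{\rm B}+H^{\nu/d-q}\big)^\theta.$$
Sum over the levels $2^iH\le\|f\|_\infty$, $i\ge0$. Both resulting series are geometric, and
$$\int_{f\ge H}f\le C\widetilde D(f)^\theta+CH^{-\theta(q-\nu/d)}.\qquad∎$$

## 5. Proof of Proposition 2.2 for the Boltzmann–Nordheim operator

We follow the compactness argument of Lions [Li] for the classical equation. It uses two known facts about a function $0\le M\le1$ with $\int(1+|v|^2)M<\infty$.

- **(F1)** (Bouchut–Desvillettes [BD].) The gain term $\Gamma(M)=\iint M'M'_*\,d\sigma\,dv_*$ satisfies $\|\Gamma(M)\|_{\dot H^{(d-1)/2}}\le C\|(1+|v|)M\|_{L^2}^2$.
- **(F2)** (Classical; see [Li, Vi].) If $M\not\equiv0$ and $MM_*=M'M'_*$ a.e., then $M=Ae^{-\beta|v-p|^2/2}$ with $A,\beta>0$.

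Let $f_j$ satisfy (2.2), and put $M_j=f_j/(1+f_j)\le\min(1,f_j)$. By Corollary 4.2, $\liminf\int M_j>0$. Put
$$\Delta_j=M_jM_{j*}-M'_jM'_{j*}.$$
Both $|X-Y|$ and $|\log(X/Y)|$ are at least $|\Delta_j|$, so $\iiint B\Delta_j^2\to0$. Since $B>0$ a.e., $\Delta_j\to0$ locally in measure. Also $|\Delta_j|\le1$ and $\iiint(|v|^2+|v_*|^2)|\Delta_j|\le4E_0$. Hence $\Delta_j\to0$ in $L^1(d\sigma\,dv_*\,dv)$. In particular,
$$M_j\int M_j-\Gamma(M_j)\to0\quad\text{in }L^1(\mathbb R^d).$$

By (F1) and the bound $\|\Gamma(M_j)\|_1\le1$, the functions $\Gamma(M_j)$ are bounded in $H^{(d-1)/2}$. They are therefore precompact in $L^1_{\rm loc}$. Using the energy bound, we obtain a subsequence with $M_j\to M$ in $L^1$ and a.e. The limit is nonzero and satisfies $MM_*=M'M'_*$ a.e. By (F2) it is a Gaussian, and $A\le1$ because $M\le1$.

Thus $f_j$ converges a.e. to the Bose–Einstein function $M/(1-M)$. By Corollary 4.2, the energy bound and Vitali's theorem, it converges in $L^1$. This is the required contradiction. ∎

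## 6. Bounded solutions: proof of Corollary 2

*Local theory.* The quartic terms in $Y-X$ cancel:
$$Y-X=f'f'_*(1+f+f_*)-ff_*(1+f'+f'_*).$$
For $-d<\gamma\le0$ we have $\int|z|^\gamma|F(v+z)|\,dz\le C\|F\|$, where $\|F\|=\|F\|_1+\|F\|_\infty$. Splitting according to the sign of $\vartheta$ and using (3.1) gives
$$\iint B\,|F_1(v')F_2(v'_*)|\,d\sigma\,dv_*\le C\big(\|F_1\|\,\|F_2\|_\infty+\|F_1\|_\infty\|F_2\|\big).$$
Together with the pre-post collisional change of variables, these bounds show that $Q_{\rm B}$ is a sum of bounded bilinear and trilinear maps on $L^\infty\cap L^1((1+|v|^2)dv)$. The same holds on $e^{-\alpha|v|^2}L^\infty_{x,v}$, because $|v'|^2+|v'_*|^2=|v|^2+|v_*|^2$. Free transport is an isometry of the latter space.

In both cases, Picard iteration gives a unique maximal solution, whose norm tends to infinity if its lifespan is finite. The solution is nonnegative, since the gain term preserves nonnegativity and the loss term is $f$ times a bounded function. The function $(1+|v|^2+|v_*|^2)B(X+Y)$ is integrable, so mass, momentum and energy are conserved. In case (a), only the $L^\infty$ part of the norm can therefore diverge.

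Corollary 2 now follows from Theorem 1 and the next lemma.

**Lemma 6.1.** *Let $-d<\gamma\le1$ and let $b$ be bounded. Let $f\ge0$ be a mild solution on $[0,T]$ such that $f$ and $\int(1+|v|^2)f\,dv$ are bounded uniformly in $(t,x)$. Then the entropy inequality in (1.3) holds.*

*Proof.* Let $g_k=\min(g,k)$, and let $s_k(f)$ be its primitive with $s_k(0)=0$. The chain rule along characteristics and symmetrization give
$$\iint s_k(f(t))-\iint s_k(f_0)=\frac14\int_0^t\!\!\int\!\!\iiint B\,(X-Y)\big(g_k(v')+g_k(v'_*)-g_k(v)-g_k(v_*)\big).$$
The integrand converges pointwise to $BJ$. It is bounded below by $-CB(ff_*G+f'f'_*G')$, where $fg=0$ when $f=0$. This lower bound is integrable, because $\iint Bf_*\,d\sigma\,dv_*\le C(1+|v|)$ and, by (2.1),
$$fg\le s(f)\le(1+|v|)f+Ce^{-|v|}.$$
Apply monotone convergence on the left and Fatou's lemma on the right. ∎

The solutions of [BE] are bounded in $L^\infty\cap L^1((1+|v|^2)dv)$ locally in time, and they conserve mass and energy. They also conserve momentum, since $(|v|+|v_*|)B(X+Y)$ is integrable. By Lemma 6.1 they are entropic.

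## 7. The Fokker–Planck operator

Fix a smooth $\phi_1$ with $\mathbf 1_{B_1}\le\phi_1\le\mathbf 1_{B_2}$, and write $\phi(v)=\phi_1(v/R)$. The following lemma serves for both $D_{\rm F}$ and $D_{\rm L}$.

**Lemma 7.1.** *Let $f_j$ be regular, with $\int f_j\to\rho\in(0,\infty)$ and $\sup_j\int|v|^2f_j<\infty$. Suppose that for every large $R$ there are bounded sequences $\beta_j$ and $p_j$, with $\liminf\beta_j>0$, such that*
$$\int_{B_R}h_j\,|\nabla g_j-\beta_j(v-p_j)|^2\to0,\qquad\limsup_j\int_{B_R}h_j\,|v-p_j|^2<\infty.$$
*Then a subsequence converges in $L^1$ to a Bose–Einstein function. If all $\beta_j=1$, the limit has $\beta=1$.*

*Proof.* Fix $R$, and pass to a subsequence along which $\beta_j$ and $p_j$ converge. For $M_j=f_j/(1+f_j)$ we have $\nabla M_j=-M_j\nabla g_j$ and $M_j^2\le h_j$. Hence
$$\nabla\big(M_je^{\beta_j|v-p_j|^2/2}\big)\to0\quad\text{in }L^2(B_R).$$
By Poincaré's inequality, a subsequence of $M_j$ converges a.e. on $B_R$ to a multiple of a Gaussian.

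For measurable $S\subset B_R$, Cauchy–Schwarz and $d\ge3$ give
$$\int_Sf_j\le C\Big(\int_S|v-p_j|^{-2}\Big)^{1/2}\le C|S|^{(d-2)/(2d)}.$$
So $f_j$ converges in $L^1(B_R)$. A diagonal argument and the energy bound give convergence in $L^1(\mathbb R^d)$. The Gaussians obtained for different large $R$ are nonzero and agree on a ball, so they coincide. Their amplitude is at most 1, because $M_j\le1$. ∎

**Proposition 7.2.** *For every $\varepsilon>0$ and every regular $f$ of finite mass $\rho$,*
$$\rho\le N_c+\varepsilon+C_\varepsilon D_{\rm F}(f).$$

*Proof.* As in [To], we use the quantity $\mathcal E=\int|v|^2h$. Expanding the square and using $h\nabla g=-\nabla f$, we get
$$D_{\rm F}\ge\int\phi\,h|v|^2-2\int f\,\nabla\cdot(\phi v).$$
Letting $R\to\infty$ gives $\mathcal E\le D_{\rm F}+2d\rho$. Split the mass at $|v|^2=8d$ and use Cauchy–Schwarz on the inner part:
$$\rho\le C\sqrt{\mathcal E}+\frac{\mathcal E}{8d}\le C+\frac{\mathcal E}{4d}\le C+\frac{D_{\rm F}}{4d}+\frac\rho2.$$
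Thus $\rho\le C_0+D_{\rm F}$.

Suppose that $\rho_j\ge N_c+\varepsilon$ and $D_{\rm F}(f_j)\to0$. Then $\rho_j$ and $\mathcal E_j$ are bounded. Lemma 7.1, with $\beta_j=1$ and $p_j=0$, gives a limit that contradicts Lemma 2.1. Hence $\rho\ge N_c+\varepsilon$ implies $D_{\rm F}\ge c_\varepsilon$, and then $\rho\le(1+C_0/c_\varepsilon)D_{\rm F}$. ∎

*Proof of Theorem 3.* Put $F=\frac12|v|^2f-s(f)$ and $W=\frac12|v|^2-g$. Then $\nabla f+vh=h\nabla W$ and $W\nabla f=\nabla F-vf$. Either transport term, multiplied by $\phi$ or by $\phi W$, is a divergence in $x$. For $f>0$ we therefore have
$$\frac d{dt}\iint\phi f=\iint\big(f\Delta\phi-h\,v\cdot\nabla\phi\big),$$
$$\frac d{dt}\iint\phi F+\iint\phi\,h|\nabla W|^2=\iint\big(F\Delta\phi+(f-hW)\,v\cdot\nabla\phi\big).$$
If $f$ has zeros, use $s(f+\delta)$ in place of $s(f)$ and let $\delta\to0$. Fatou's lemma then gives the second relation, integrated in time, with $\le$ in place of equality.

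Since $f$ is bounded, $|F|+h+h|W|\le C\big((1+|v|^2)f+s(f)\big)$, which is integrable by (2.1). So both right sides, integrated in time, tend to zero as $R\to\infty$. Hence mass is conserved, and
$$\int_0^T\!\!\int D_{\rm F}(f)\,dx\,dt\le\iint F(0)-\iint F(T)\le\tfrac12\iint|v|^2f_0+C.$$
The last step uses (2.1) with $\alpha=|v|^2/2$.

Proposition 7.2 with $\varepsilon/2$, integrated in $x$, gives $\int D_{\rm F}(f)\,dx\ge c_\varepsilon>0$ at every time. The theorem follows. ∎

## 8. Proof of Proposition 2.2 for the Landau operator

Let $f=f_j$ satisfy (2.2) with $D=D_{\rm L}$. It suffices to verify the hypotheses of Lemma 7.1. Fix a large $R$. Below, $c$, $C$ and the constants in $O(\cdot)$ are independent of $R$ and $j$, while $o(\cdot)$ refers to $j\to\infty$ at fixed $R$.

*Step 1: $\nabla g$ is close to an affine field.* The algebra here is in the spirit of Desvillettes and Villani [DV]. Let $dm=\phi h\,dv$, with total mass $|m|$ and barycentre $\bar v\in B_{2R}$. Put $w=v-\bar v$. Let $0<\lambda_1\le\dots\le\lambda_d$ be the eigenvalues of $\Sigma=\int w\otimes w\,dm$.

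Choose $\beta\in\mathbb R$ and $\ell\in\mathbb R^d$ so that
$$\xi=\nabla g-\beta w-\ell\quad\text{satisfies}\quad\int\xi\,dm=0,\qquad\int w\cdot\xi\,dm=0.$$
Put $Z=\int|\xi|^2dm$ and $\mathsf A=\int w\otimes\xi\,dm$, so that $\operatorname{tr}\mathsf A=0$. We have
$$(v-v_*)\wedge(\nabla g-\nabla g_*)=w\wedge\xi+w_*\wedge\xi_*-(w\wedge\xi_*+w_*\wedge\xi).$$
The last bracket has zero mean in each variable separately. It is therefore orthogonal to the first two terms in $L^2(m\otimes m)$. Its squared norm is
$$2\int\xi\cdot\big((\operatorname{tr}\Sigma)I-\Sigma\big)\xi\,dm+2|\mathsf A|^2-2(\operatorname{tr}\mathsf A)^2\ge2\lambda_1Z.$$
Since $\gamma\le0$, we have $|v-v_*|^\gamma\ge(4R)^\gamma\phi\phi_*$. It follows that $\lambda_1Z=o(1)$.

*Step 2: bounds on the parameters.* Integration by parts and the energy bound give
$$\beta\Sigma+\mathsf A=\int w\otimes\nabla g\,dm=\int f\,(\phi I+w\otimes\nabla\phi)=I+O(R^{-2}).$$
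Testing on eigenvectors of $\Sigma$, we obtain
$$|\beta\lambda_i-1|\le CR^{-2}+\sqrt{\lambda_iZ}.$$
For $R$ and then $j$ large, the case $i=1$ gives $\beta\lambda_1\in[\frac12,2]$. Thus $\beta>0$ and $Z=o(\beta)$. The same inequality now gives $\beta\lambda_i\in[\frac12,2]$ for every $i$.

Next, $|m|\,\ell=\int f\,\nabla\phi=O(R^{-3})$, while $|m|\ge\lambda_1/(4R)^2\ge c/(\beta R^2)$. Hence $|\ell|/\beta\le C/R$. Put $p=\bar v-\ell/\beta$ and $y=v-p$. Then $|p|\le3R$ and $\xi=\nabla g-\beta y$, and
$$\int\phi h\,|\nabla g-\beta y|^2=o(\beta),\qquad\beta\int\phi h\,|y|^2=\beta\operatorname{tr}\Sigma+\frac{|m|\,|\ell|^2}\beta\le C. \tag{8.1}$$
By Cauchy–Schwarz,
$$\tfrac12\le\int\phi f\le\Big(\int\phi h|y|^2\Big)^{1/2}\Big(\int_{B_{2R}}|y|^{-2}\Big)^{1/2}.$$
Therefore $\beta\le CR^{d-2}$.

*Step 3: $\beta$ stays away from zero.* Put $r=\beta|y|^2f$. Using $\nabla f=-h(\beta y+\xi)$, we compute
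$$\nabla\cdot\Big(\frac{yf}{1+r}\Big)=\frac{d\,f+(d-3)fr-r-h\,y\cdot\xi}{(1+r)^2}.$$
Multiply by $\phi$ and integrate. Use $d\ge3$, the bound $|y|\le5R$ on $B_{2R}$, and (8.1). This gives
$$d\int\frac{\phi f}{(1+r)^2}\le\int\phi r+\int\phi h|y||\xi|+\int f|y||\nabla\phi|\le25R^2\beta+o(1)+CR^{-2}.$$
We have $\frac12\le\int\phi f\le1$, and $\int\phi fr\le C$ by (8.1). By Jensen's inequality, the left side is at least a constant $c>0$ independent of $R$. Hence $\liminf_j\beta>0$ for every large $R$.

Thus $\beta$ and $p$ are bounded and $\beta$ stays away from zero. By (8.1), Lemma 7.1 applies, and a subsequence of $f_j$ converges in $L^1$ to a Bose–Einstein function. This completes the proof of Proposition 2.2, and with it the proof of Theorem 1. ∎
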